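\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\hY}{\widehat{Y}}
\newcommand{\dBM}{d_{\mathrm{BM}}}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title[Rigidity of Reeb pseudo-rotations]{Rigidity of Reeb pseudo-rotations in dimension three and symplectic ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if a smooth star-shaped domain in $\R^4$ has only finitely many closed characteristics on its boundary, then its interior is symplectomorphic to an irrational ellipsoid. More generally, a contact form with exactly two simple Reeb orbits on a closed three-manifold is a $C^0$-limit of forms strictly contactomorphic to the linear model with the same periods. No arithmetic condition is required. The main tool is an estimate that bounds the Banach--Mazur distance to an ellipsoid by the deviation of linking numbers from linear growth. The same estimate traps every strictly convex domain, up to an arbitrarily small rescaling, between two ellipsoids determined by its boundary dynamics.
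\end{abstract}

\maketitle

\section{Introduction}

\subsection{From linking numbers to rigidity}

In 1978, Rabinowitz \cite{Rab78} proved that the boundary of every smooth star-shaped domain in $\R^{2n}$ carries a closed characteristic. In $\R^4$ much more is known. Hofer, Wysocki and Zehnder \cite{HWZ98} showed that a strictly convex domain has either two or infinitely many closed characteristics, and Cristofaro-Gardiner, Hryniewicz, Hutchings and Liu \cite{CHHLb} extended this to all star-shaped domains. The first alternative occurs for the ellipsoid
\[
E(a,b)=\Big\{(z_1,z_2)\in\mathbb{C}^2:\frac{\pi|z_1|^2}{a}+\frac{\pi|z_2|^2}{b}\le1\Big\},\qquad a/b\notin\mathbb{Q}.
\]
This leads to a linearization problem: how closely must a system with two periodic orbits resemble the ellipsoid?

We call a contact form on a closed connected three-manifold a \emph{Reeb pseudo-rotation} if it has exactly two simple Reeb orbits. The linear examples are the restriction $\lambda_{a,b}$ of the standard Liouville form to $\partial E(a,b)$, and its quotients $\lambda^{p,q}_{a,b}$ by the action of $\Z/p\Z$ generated by
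\begin{equation}\label{eq:action}
(z_1,z_2)\mapsto(e^{2\pi i/p}z_1,e^{2\pi iq/p}z_2),\qquad \gcd(p,q)=1.
\end{equation}
By \cite{CHHLa}, every Reeb pseudo-rotation lives on a lens space, and on $S^3$ its periods, rotation numbers and volume satisfy the same relations as those of an ellipsoid. However, it need not be conjugate to a linear example. Indeed, its flow can be ergodic \cite{Kat73,AGZ22}.

We therefore compare contact forms through the contact Banach--Mazur pseudo-distance (cf. \cite{RZ21,ABE25})
\[
\dBM(\lambda,\lambda')=\inf\big\{\max|\ln f| : \Phi^*\lambda'=f\lambda,\ f>0,\ \Phi\text{ a diffeomorphism}\big\}.
\]

For pseudo-rotations of surfaces there is a developed rigidity theory. On the disk, they are $C^0$-limits of periodic maps \cite{Bra15}, and their iterates return close to the identity when the rotation number is not of Brjuno type \cite{AFLXZ20}. On the two-torus, Chang, Wang and Zhou \cite{CWZ26} recently measured how far orbits deviate from linear motion, and turned this deviation, through a free-disk estimate, into an explicit bound for the distance from an iterate to the identity. Our estimate for Reeb flows has a similar form. The displacement of an orbit is replaced by its linking number with a periodic orbit, and the $C^0$-distance by $\dBM$.

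Let $\gamma$ be a simple Reeb orbit of a contact form $\lambda$ on $S^3$. We denote by $L_T(x)$ the number of turns that the orbit of $x$ makes around $\gamma$ during the time interval $[0,T]$. The precise definition is in Section~\ref{sec:deviation}.

\begin{definition}
For $b,T>0$, the \emph{linking deviation} of $\lambda$ around $\gamma$ is
\[
\Delta_T(\gamma,b)=\sup_x\Big|\frac{b\,L_T(x)}{T}-1\Big|.
\]
The \emph{extremal linking rates} are
\[
\ell_-=\lim_{T\to\infty}\inf_x\frac{L_T(x)}{T},\qquad
\ell_+=\lim_{T\to\infty}\sup_x\frac{L_T(x)}{T}.
\]
\end{definition}

Our first result gives rigidity for all Reeb pseudo-rotations.

\begin{maintheorem}\label{thm:pseudo}
Let $\lambda$ be a Reeb pseudo-rotation on a closed connected three-manifold $Y$, with periods $a$ and $b$, and let $p=|\pi_1(Y)|$. Then there exists $q$ coprime to $p$ such that
\[
\dBM\big(\lambda,\lambda^{p,q}_{pa,pb}\big)=0.
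\]
In particular, $\dBM(\lambda,\lambda_{a,b})=0$ when $Y=S^3$.
\end{maintheorem}

It rests on the following quantitative statement, in which the number of periodic orbits is arbitrary.

\begin{maintheorem}\label{thm:general}
Let $\lambda$ be a contact form on $S^3$, and let $\gamma$ be an unknotted simple Reeb orbit of period $a$ with $\ell_->0$. For all $b,\varepsilon>0$ there is a diffeomorphism $\Phi:S^3\to\partial E(a,b)$ such that $\Phi^*\lambda_{a,b}=f\lambda$ and
\[
e^{-\varepsilon}\min\{1,b\ell_-\}\le f\le e^{\varepsilon}\max\{1,b\ell_+\}.
\]
\end{maintheorem}

Let us explain the argument and its sources. Averaging along the flow, as in the theory of asymptotic cycles \cite{Sch57,Hry20}, gives a closed one-form on $S^3\setminus\gamma$ whose value on the Reeb field is $L_T/T$. We push $\lambda$ towards a multiple of this closed form, which is the deformation behind Giroux's uniqueness theorem for open books \cite{Gir02}. The new point is that the conformal factor in Gray's theorem along this deformation is controlled by the linking deviation alone. Near the end of the deformation, $\lambda$ and $\lambda_{a,b}$ can be joined at an arbitrarily small cost. For Theorem~\ref{thm:pseudo}, it then remains to show that the deviation tends to zero. We deduce this from Kac's formula and a theorem of Bechara Senior, Le Calvez and Pirnapasov \cite{BLP} on disk maps.

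\begin{remark}
The rigidity theorems of \cite{CWZ26} assume a power bound on the deviation and a Liouville-type condition on the rotation vector. Here any sublinear bound suffices, and there is no condition on $a/b$. This is possible because $\dBM$ is invariant under changes of coordinates, so the growth of derivatives plays no role.
\end{remark}

\subsection{From rigidity to symplectic ellipsoids}

By a \emph{star-shaped domain} we mean a compact set $X\subset\R^4$ with $0\in\Int X$ and with smooth boundary transverse to the radial vector field. Its closed characteristics are the simple Reeb orbits of the Liouville form on $\partial X$, and their actions are the periods.

Suppose that $X$ has only two closed characteristics. Then it has the volume of the ellipsoid with the same actions \cite{CHHLa}. Edtmair \cite{Edt24} showed that a suitable disk-like global surface of section of area $a$ yields an embedding into the cylinder of area $a$, which bounds the capacities of $X$ from above. To our knowledge, neither the symplectomorphism type of $\Int X$ nor even its Gromov width has been determined in general. We settle this problem.

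\begin{maintheorem}\label{thm:ellipsoid}
Let $X\subset\R^4$ be a star-shaped domain with finitely many closed characteristics. Then $\Int X$ is symplectomorphic to $\Int E(a,b)$, where $a$ and $b$ are the actions of its two closed characteristics.
\end{maintheorem}

Thus every symplectic embedding problem for $\Int X$ is a problem about an ellipsoid. In particular, all normalized symplectic capacities of $X$ equal $\min\{a,b\}$.

\begin{remark}
The interior cannot be replaced by the closed domain, because of the ergodic examples in \cite{Kat73,AGZ22}. That symplectomorphic interiors can have different boundary dynamics was discovered by Eliashberg and Hofer \cite{EH96}. Theorem~\ref{thm:ellipsoid} shows that the interior forgets the nonlinear behavior of every pseudo-rotation.
\end{remark}

For general domains, Theorem~\ref{thm:general} gives two-sided bounds.

\begin{maincorollary}\label{cor:sandwich}
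Let $X\subset\R^4$ be a star-shaped domain, and let $\gamma$ be an unknotted closed characteristic of action $a$ with $\ell_->0$. For every $0<c<1$ there are symplectic embeddings
\[
c\,E(a,1/\ell_+)\hookrightarrow X,\qquad c\,X\hookrightarrow E(a,1/\ell_-).
\]
Hence every normalized capacity of $X$ lies between $\min\{a,1/\ell_+\}$ and $\min\{a,1/\ell_-\}$. If $a\ell_+\le1$, they all equal $a$.
\end{maincorollary}

\begin{remark}
On a strictly convex domain, the binding of the disk-like section of \cite{HWZ98} has positive rotation number in the Seifert framing. By Lemma~\ref{lem:positive}, Corollary~\ref{cor:sandwich} therefore applies to every such domain. The closest earlier results are \cite{Edt24} and \cite{ABE25}. They prove the equality of normalized capacities near the ball, and the latter also relates Banach--Mazur geodesics to invariant measures. The first embedding is in the spirit of Opshtein's construction of ellipsoids from polarizations \cite{Ops07}. For the relation between action and linking, see \cite{BHS21}.
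\end{remark}

\subsection*{Organization}

Section~\ref{sec:pre} collects the results that we cite, defines the linking deviation, and deduces Theorem~\ref{thm:ellipsoid} and Corollary~\ref{cor:sandwich} from the first two theorems. Section~\ref{sec:general} contains the key estimate, Lemma~\ref{lem:key}, and the proof of Theorem~\ref{thm:general}. Theorem~\ref{thm:pseudo} is proved for the sphere in Section~\ref{sec:sphere} and for lens spaces in Section~\ref{sec:lens}.

\section{Preliminaries}\label{sec:pre}

\subsection{Notations}

All manifolds, maps and forms are $C^\infty$ unless stated otherwise. Angles take values in $\T=\R/\Z$. A contact form $\lambda$ orients the manifold by $\lambda\wedge d\lambda$, and inequalities between three-forms refer to this orientation. We denote the Reeb vector field by $R$ and its flow by $g^t$.

On $\mathbb{C}^2$ we put $I_j=\pi|z_j|^2$ and $z_j=|z_j|e^{2\pi i\theta_j}$. The Liouville form is $I_1\,d\theta_1+I_2\,d\theta_2$, and $\lambda_X$ denotes its restriction to the boundary of a star-shaped domain $X$. The Reeb field of $\lambda_{a,b}$ is $a^{-1}\partial_{\theta_1}+b^{-1}\partial_{\theta_2}$.

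We fix a smooth nondecreasing function $\chi:\R\to[0,1]$ with $\chi=0$ on $(-\infty,\frac12]$ and $\chi=1$ on $[1,\infty)$.

\subsection{Gray's theorem}

Let $\Lambda_t$ be a smooth path of contact forms on a closed three-manifold. Gray's theorem \cite[Theorem 2.2.2]{Gei08} and its proof give an isotopy $\Phi_t$, starting at the identity, such that
\begin{equation}\label{eq:gray}
\Phi_t^*\Lambda_t=f_t\Lambda_0,\qquad
\partial_t\ln f_t=\Big(\frac{\partial_t\Lambda_t\wedge d\Lambda_t}{\Lambda_t\wedge d\Lambda_t}\Big)\circ\Phi_t .
\end{equation}
The quotient is the value of $\partial_t\Lambda_t$ on the Reeb field of $\Lambda_t$. The vector field generating $\Phi_t$ is uniquely determined by the path if it is required to lie in $\ker\Lambda_t$. Hence $\Phi_t$ commutes with any diffeomorphism that preserves all the forms $\Lambda_t$.

\subsection{Deviation property}\label{sec:deviation}

Let $\gamma$ be a simple Reeb orbit of period $a$ in $(S^3,\lambda)$. We call tubular coordinates $(\theta,z)\in\T\times\{|z|\le r_0\}$ around $\gamma=\{z=0\}$ \emph{adapted} if, with $z=x+iy=re^{2\pi i\varphi}$:
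\begin{itemize}
\item $\lambda=a\,d\theta$ at every point of $\gamma$, and $d\theta\wedge dx\wedge dy>0$;
\item the circles $\{z=\mathrm{const}\ne0\}$ have linking number zero with $\gamma$.
\end{itemize}
To construct them, parametrize $\gamma$ proportionally to time, take transverse disks tangent to $\ker\lambda$ along $\gamma$, and multiply $z$ by a suitable power of $e^{2\pi i\theta}$. By the second condition, after shrinking $r_0$, the form $d\varphi$ extends to a closed one-form $\eta_0$ on $S^3\setminus\gamma$. Its integral over a loop is the linking number of that loop with $\gamma$.

Let $\hY$ be the compact manifold obtained from $S^3\setminus\gamma$ by adding the torus $\{r=0\}$, with boundary coordinates $(\theta,r,\varphi)$. Both $R$ and $\eta_0$ extend smoothly to $\hY$. On $\partial\hY$, the field $R$ is tangent to the boundary and $d\theta(R)=1/a$. We define
\[
L_T(x)=\int_0^T\eta_0(R)(g^tx)\,dt,\qquad x\in\hY .
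\]
Other choices change $\eta_0$ by the differential of a smooth function on $\hY$, and hence change $L_T$ by a bounded amount. By the usual argument with empirical measures, the limits $\ell_\pm$ exist, and
\begin{equation}\label{eq:measures}
\ell_-=\min_\mu\int\eta_0(R)\,d\mu,\qquad \ell_+=\max_\mu\int\eta_0(R)\,d\mu,
\end{equation}
where $\mu$ ranges over the invariant probability measures on $\hY$. Both extrema are attained at ergodic measures.

On $\partial\hY$, the map $g^a$ restricts to a diffeomorphism of each meridian circle $\{\theta=\mathrm{const}\}$. Thus $L_T/T$ converges there to a constant $\rho/a$. The number $\rho$ is the \emph{rotation number} of $\gamma$ in the Seifert framing.

For $T>0$ we will use the averaged form
\begin{equation}\label{eq:average}
\eta=\frac1T\int_0^T(g^t)^*\eta_0\,dt=\eta_0+du,\qquad u=\frac1T\int_0^TL_t\,dt .
\end{equation}
The second equality follows from Cartan's formula. This form satisfies
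\begin{equation}\label{eq:eta}
\eta(R)=L_T/T\ \text{ on }\hY,\qquad \eta(\partial_\varphi)>0\ \text{ on }\partial\hY .
\end{equation}
The inequality holds because $g^t$ maps meridian circles to meridian circles and preserves their orientation.

Recall that a \emph{disk-like global surface of section} bounded by $\gamma$ is an embedded disk with boundary $\gamma$, whose interior is transverse to $R$ and meets every other orbit in both time directions.

\begin{lemma}\label{lem:positive}
If $\gamma$ bounds a disk-like global surface of section and $\rho>0$, then $\ell_->0$.
\end{lemma}

\begin{proof}
We show that $\int\eta_0(R)\,d\mu>0$ for every ergodic $\mu$. If $\mu$ is supported on $\partial\hY$, the integral equals $\rho/a$.

Otherwise $\mu$ is carried by $S^3\setminus\gamma$. Let $D_0$ be the section, oriented so that its boundary is $\gamma$. Since $\int_{D_0}d\lambda=a>0$, all crossings of $D_0$ are positive. Every orbit meets $\Int D_0$, so some flow box over a compact part of $\Int D_0$ has positive measure. By the ergodic theorem, almost every orbit crosses $D_0$ with positive frequency.

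Choose such a point $x\notin D_0$ that is recurrent and satisfies $L_T(x)/T\to\int\eta_0(R)\,d\mu$. Close long orbit segments of $x$ by short arcs disjoint from $D_0$. The linking number of the resulting loop with $\gamma$ equals the number of crossings, and it also equals $L_T(x)+o(1)$. So the integral is positive.
\end{proof}

\subsection{Some properties of pseudo-rotations}

We use the following known results. An orbit is \emph{irrationally elliptic} if its linearized return map is conjugate to an irrational rotation.

\begin{theorem}[\cite{CHHLb}]\label{thm:two}
A contact form on $S^3$ with finitely many simple Reeb orbits has exactly two.
\end{theorem}

\begin{theorem}[\cite{CHHLa}]\label{thm:structure}
Let $\lambda$ be a Reeb pseudo-rotation on $Y$. Then $Y$ is $S^3$ or a lens space. The two orbits are irrationally elliptic, and they are the core circles of a genus one Heegaard splitting. If $Y=S^3$, then one of the orbits, say $\gamma$, bounds a disk-like global surface of section. Its rotation number in the Seifert framing is $a/b$, where $a$ is the period of $\gamma$ and $b$ is the period of the other orbit.
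\end{theorem}

\begin{theorem}[{\cite[Theorem 1.4]{BLP}}]\label{thm:BLP}
Let $\psi$ be an area-preserving $C^1$ diffeomorphism of the closed unit disk which fixes the origin, has no other periodic point, and restricts to a rotation on the boundary circle. Let $\nu$ be a primitive of the area form, and let $\sigma$ satisfy $d\sigma=\psi^*\nu-\nu$. Then the Birkhoff averages $\frac1n\sum_{j<n}\sigma\circ\psi^j$ converge at every point, and the limit is constant.
\end{theorem}

\subsection{Rigidity criterion for ellipsoids}

We need two facts from four-dimensional symplectic topology.
\begin{itemize}
\item The group of coorientation-preserving contactomorphisms of the standard contact $S^3$ is connected \cite{Eli92,EM21}.
\item Any two symplectic embeddings of a closed ellipsoid into an open ellipsoid in $\R^4$ are isotopic through symplectic embeddings \cite{McD09,CG19}.
\end{itemize}

\begin{lemma}\label{lem:extend}
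Let $X,X'$ be star-shaped domains, and let $\Phi:\partial X\to\partial X'$ be a diffeomorphism with $\Phi^*\lambda_{X'}=f\lambda_X$ and $0<m\le f\le M$. For every $c>0$ there is a symplectomorphism $F$ of $\R^4$ such that
\[
cM^{-1/2}X'\subset F(cX)\subset cm^{-1/2}X'.
\]
\end{lemma}

\begin{proof}
Define $F_0(tx)=tf(x)^{-1/2}\Phi(x)$ for $x\in\partial X$ and $t>0$. This map preserves the Liouville form on $\R^4\setminus\{0\}$ and satisfies the required inclusions away from the origin.

Under radial projection, $\Phi$ is a coorientation-preserving contactomorphism of the standard $S^3$, so it is contact isotopic to the identity. This isotopy lifts to a Hamiltonian isotopy of $\R^4\setminus\{0\}$ that commutes with dilations and ends at $F_0$. Cutting off its Hamiltonian near the origin gives a symplectomorphism $F$ of $\R^4$ that equals $F_0$ outside an arbitrarily small ball.
\end{proof}

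\begin{lemma}\label{lem:criterion}
If $X$ is star-shaped and $\dBM(\lambda_X,\lambda_{a,b})=0$, then $\Int X$ is symplectomorphic to $\Int E(a,b)$.
\end{lemma}

\begin{proof}
Write $E=E(a,b)$, and choose a strictly increasing sequence $0<c_k\to1$. By Lemma~\ref{lem:extend}, there are symplectomorphisms $F_k$ such that $U_k=F_k(c_kE)$ lies between $c_ke^{-\varepsilon_k}X$ and $c_ke^{\varepsilon_k}X$, with $\varepsilon_k$ as small as we wish. We can thus arrange that $U_k\subset\Int U_{k+1}$ and $\bigcup_kU_k=\Int X$.

We construct symplectomorphisms $e_k:c_kE\to U_k$ such that $e_{k+1}$ extends $e_k$, starting with $e_1=F_1$. Given $e_k$, the map $F_{k+1}^{-1}e_k$ embeds $c_kE$ into $\Int(c_{k+1}E)$, so it is isotopic to the inclusion. As $c_kE$ is simply connected, the isotopy extends to a compactly supported Hamiltonian isotopy of $\Int(c_{k+1}E)$. Its time-one map $G$ equals $F_{k+1}^{-1}e_k$ on $c_kE$, and we put $e_{k+1}=F_{k+1}G$. The union of the maps $e_k$ is a symplectomorphism from $\Int E$ onto $\Int X$.
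\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ellipsoid}]
By Theorem~\ref{thm:two}, $\lambda_X$ is a Reeb pseudo-rotation. Theorem~\ref{thm:pseudo} gives $\dBM(\lambda_X,\lambda_{a,b})=0$, and Lemma~\ref{lem:criterion} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sandwich}]
Theorem~\ref{thm:general} gives $f\le e^\varepsilon$ when $b=1/\ell_+$, and $f\ge e^{-\varepsilon}$ when $b=1/\ell_-$. Lemma~\ref{lem:extend} turns these bounds into the two embeddings. The statement on capacities follows because every normalized capacity of $E(a,b)$ equals $\min\{a,b\}$.
\end{proof}

\section{Results on general Reeb flows}\label{sec:general}

The following lemma converts a bound on linking at a single time $T$ into a bound on the conformal factor.

\begin{lemma}\label{lem:key}
Let $\gamma$ be an unknotted simple Reeb orbit of period $a$ in $(S^3,\lambda)$. Suppose that $b,T>0$ and $0<m\le1\le M$ satisfy
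\[
m\le b\,L_T/T\le M\quad\text{on }\hY .
\]
Then for every $\varepsilon>0$ there is a diffeomorphism $\Phi:S^3\to\partial E(a,b)$ such that $\Phi^*\lambda_{a,b}=f\lambda$ with $e^{-\varepsilon}m\le f\le e^{\varepsilon}M$.
\end{lemma}

\begin{proof}
Let $\eta=\eta_0+du$ be the form \eqref{eq:average}, and put $\beta=b\eta$. By \eqref{eq:eta}, we have $m\le\beta(R)\le M$. We shrink $r_0$ so that $r_0^2<b$ and so that $\eta(\partial_\varphi)=1+\partial_\varphi u$ is positive on the tube $\{r\le r_0\}\subset\hY$.

\smallskip
\emph{Step 1: identification with the ellipsoid.}
The form $\eta$ has integer periods, so $\eta=d\Theta$ for a map $\Theta:\hY\to\T$ that equals $\varphi+u$ on the tube. This map and its restriction to $\partial\hY$ are submersions, so $\Theta$ is a fibration. Since $\gamma$ is unknotted, $\Theta$ induces an isomorphism of fundamental groups. Its fibers are therefore closed disks.

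The functions $(\theta,r,\Theta)$ are coordinates on the tube. Choose a vector field $V$ on $\hY$ with $\eta(V)=1$ that equals $\partial/\partial\Theta$ in these coordinates. Its time-one map on a fiber is the identity near the boundary. By Smale's theorem \cite{Sma59}, it is isotopic to the identity relative to a collar. Hence, after shrinking $r_0$, the collar coordinates extend to a trivialization of the fibration.

The set $\partial E(a,b)\setminus\{z_2=0\}$ is the product of the disk $\{I_1<a\}$ with the $\theta_2$-circle. We thus obtain a diffeomorphism $\Psi_0$ from $S^3\setminus\gamma$ onto this set such that
\[
\theta_2\circ\Psi_0=\Theta\ \text{ everywhere},\qquad (\theta_1,I_2)\circ\Psi_0=(\theta,r^2)\ \text{ on the tube}.
\]

This map need not extend smoothly across $\gamma$, so we modify it. For $0<\delta<r_0$, put
\[
\varphi_\delta=\varphi+\chi(2r/\delta)\,u .
\]
Then $\partial_\varphi\varphi_\delta\ge\min\{1,\eta(\partial_\varphi)\}>0$. Let $\Psi$ equal $\Psi_0$ outside the tube, and define it on the tube by $(\theta_1,I_2,\theta_2)=(\theta,r^2,\varphi_\delta)$. Near $\gamma$ this reads $z_2=z/\sqrt\pi$, so $\Psi:S^3\to\partial E(a,b)$ is a diffeomorphism.

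Put $\lambda'=\Psi^*\lambda_{a,b}$, and let $R'$ be its Reeb field. On the tube,
\begin{equation}\label{eq:lambdaprime}
\lambda'=a\,d\theta+r^2\Big(d\varphi_\delta-\frac ab\,d\theta\Big).
\end{equation}
Outside $\{r<\delta/2\}$ we have $\Psi=\Psi_0$, and hence $\beta(R')=1$ there.

\smallskip
\emph{Step 2: estimates near $\gamma$.}
Fix a Riemannian metric on $S^3$ with positive volume form $\Omega$. In the rest of the proof, $c$ and $C$ denote positive constants that are independent of $\delta$ and of the parameters $s,t$ below. Put
\[
\lambda_s=(1-s)\lambda+s\lambda',\qquad 0\le s\le1 .
\]
Since $u$ is smooth on $\hY$, we have $|\eta|\le C/r$ and $|d\varphi_\delta|\le C/r$ on $\{0<r\le\delta\}$. We also have $d\theta\wedge dr\wedge d\varphi\ge(c/r)\,\Omega$. Using \eqref{eq:lambdaprime} and the properties of adapted coordinates, we get for small $\delta$
\begin{equation}\label{eq:basic}
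|\lambda_s-a\,d\theta|\le Cr,\qquad|d\lambda_s|\le C,\qquad d\theta\wedge d\lambda_s\ge c\,\Omega
\end{equation}
on $\{r\le\delta\}$. Moreover, $d\theta\wedge dr\wedge\eta=\eta(\partial_\varphi)\,d\theta\wedge dr\wedge d\varphi$. It follows that, for small $\delta$,
\begin{equation}\label{eq:positive}
\lambda_s\wedge d\lambda_s\ge c\,\Omega,\qquad\lambda_s\wedge dr\wedge\beta\ge\frac cr\,\Omega\qquad\text{on }\{0<r\le\delta\}.
\end{equation}
The first inequality also holds on $\gamma$ by continuity. In particular, $\lambda$ and $\lambda'$ define the same orientation of $S^3$.

Outside $\{r<\delta/2\}$ we have
\[
\beta\wedge d\lambda_s=(1-s)\,\beta(R)\,\lambda\wedge d\lambda+s\,\lambda'\wedge d\lambda'.
\]
Consequently,
\begin{equation}\label{eq:pages}
\begin{aligned}
&\beta\wedge d\lambda_s>0&&\text{outside }\{r<\delta/2\},\\
&\beta\wedge d\lambda_s\ge c\,\Omega&&\text{on }\{\delta/2\le r\le\delta\}.
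\end{aligned}
\end{equation}

\smallskip
\emph{Step 3: the deformation.}
Let $\kappa=\chi(r/\delta)$ on the tube and $\kappa=1$ elsewhere. For $0\le t<1$, put $w=t\kappa$ and
\[
\Lambda=\Lambda_{s,t}=(1-w)\lambda_s+w\beta .
\]
Since $\kappa$ vanishes on $\{r\le\delta/2\}$, this is a smooth one-form on $S^3$. As $\beta$ is closed,
\[
d\Lambda=(1-w)\,d\lambda_s+dw\wedge(\beta-\lambda_s).
\]
With $\zeta=\lambda'-\lambda$, a direct computation gives
\begin{align}
\Lambda\wedge d\Lambda&=(1-w)\big((1-w)\lambda_s\wedge d\lambda_s+w\,\beta\wedge d\lambda_s\big)+\lambda_s\wedge dw\wedge\beta,\label{eq:vol}\\
\partial_t\Lambda\wedge d\Lambda&=\kappa(1-w)\,(\beta-\lambda_s)\wedge d\lambda_s,\label{eq:dt}\\
\partial_s\Lambda\wedge d\Lambda&=(1-w)^2\,\zeta\wedge d\lambda_s+(1-w)\,\zeta\wedge dw\wedge(\beta-\lambda_s).\label{eq:ds}
\end{align}
Here $dw=w'\,dr$, where $w'\ge0$ is supported in $\{\delta/2\le r\le\delta\}$. By \eqref{eq:positive}, the last term in \eqref{eq:vol} is nonnegative.

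For a number $t_1<1$ to be chosen, we follow the three paths
\[
\lambda=\Lambda_{0,0}\ \longrightarrow\ \Lambda_{0,t_1}\ \longrightarrow\ \Lambda_{1,t_1}\ \longrightarrow\ \Lambda_{1,0}=\lambda'.
\]

Consider the first path, and put $h=\kappa(\beta(R)-1)$, so that $m-1\le h\le M-1$. By \eqref{eq:vol} and \eqref{eq:dt},
\[
\Lambda\wedge d\Lambda\ge(1-w)(1+th)\,\lambda\wedge d\lambda>0,\qquad
\partial_t\Lambda\wedge d\Lambda=(1-w)\,h\,\lambda\wedge d\lambda .
\]
Thus the path consists of contact forms, and the quotient in \eqref{eq:gray} lies between $0$ and $h/(1+th)$. The latter is increasing in $h$, so
\[
\frac{m-1}{1+t(m-1)}\le\frac{\partial_t\Lambda\wedge d\Lambda}{\Lambda\wedge d\Lambda}\le\frac{M-1}{1+t(M-1)}.
\]
Integrating over $[0,t_1]$, we see that the conformal factor of the first path lies in $[m,M]$.

The same computation applies to the third path, with $\lambda'$ in place of $\lambda$. Now $h=0$, because $\beta(R')=1$ on the support of $\kappa$. So this path also consists of contact forms, and its conformal factor is $1$.

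It remains to treat the second path, on which $t=t_1$. On $\{r\le\delta\}$, it follows from \eqref{eq:positive}, \eqref{eq:pages} and \eqref{eq:vol} that
\[
\Lambda\wedge d\Lambda\ge c\Big(1-w+\frac{w'}r\Big)\Omega>0 .
\]
By \eqref{eq:basic}, we have $|\zeta|\le C\delta$ there. Hence \eqref{eq:ds} gives
\[
|\partial_s\Lambda\wedge d\Lambda|\le C\delta\Big(1-w+\frac{w'}r\Big)\Omega .
\]
The quotient in \eqref{eq:gray} is therefore at most $C\delta$ in absolute value on $\{r\le\delta\}$, uniformly in $t_1$. We now fix $\delta$ so that this bound is less than $\varepsilon$.

On the compact set $S^3\setminus\{r<\delta\}$ we have $w=t_1$ and $dw=0$. There,
\begin{align*}
\Lambda\wedge d\Lambda&=(1-t_1)\big((1-t_1)\lambda_s\wedge d\lambda_s+t_1\,\beta\wedge d\lambda_s\big),\\
\partial_s\Lambda\wedge d\Lambda&=(1-t_1)^2\,\zeta\wedge d\lambda_s .
\end{align*}
By \eqref{eq:pages}, the form $\beta\wedge d\lambda_s$ is positive on this set for all $s\in[0,1]$. So for $t_1$ close to $1$, the first expression is positive and the quotient is $O(1-t_1)$. We fix $t_1$ so that the quotient is less than $\varepsilon$ in absolute value. Then the second path consists of contact forms, and its conformal factor lies in $[e^{-\varepsilon},e^\varepsilon]$.

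Composing the three Gray diffeomorphisms with $\Psi$ gives the required map $\Phi$.
\end{proof}

In terms of the linking deviation, the lemma takes the following form.

\begin{corollary}\label{cor:deviation}
Let $\gamma$ be an unknotted simple Reeb orbit of period $a$ in $(S^3,\lambda)$. Whenever $\Delta_T(\gamma,b)<1$, we have
\[
\dBM(\lambda,\lambda_{a,b})\le-\ln\big(1-\Delta_T(\gamma,b)\big).
\]
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:key} with $m=1-\Delta_T$ and $M=1+\Delta_T$, and note that $M\le1/m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Since $\ell_->0$, for large $T$ the hypothesis of Lemma~\ref{lem:key} holds with
\[
m=e^{-\varepsilon/2}\min\{1,b\ell_-\},\qquad M=e^{\varepsilon/2}\max\{1,b\ell_+\}.
\]
Now apply the lemma with $\varepsilon/2$ in place of $\varepsilon$.
\end{proof}

\section{Results on pseudo-rotations}

\subsection{The three-sphere}\label{sec:sphere}

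Let $\lambda$ be a Reeb pseudo-rotation on $S^3$. Let $\gamma$ be the orbit given by Theorem~\ref{thm:structure}, with period $a$, and let $\gamma'$ be the other orbit, with period $b$. Thus $\rho=a/b$ is positive and irrational.

We want to apply Theorem~\ref{thm:BLP} to a return map. In the smooth structure of $S^3$, the form $d\lambda$ degenerates along the boundary of any section bounded by $\gamma$. We first remove this degeneracy by means of a normal form.

\begin{lemma}\label{lem:linking}
The linking rates around $\gamma$ satisfy $\ell_-=\ell_+=1/b$.
\end{lemma}

\begin{proof}
\emph{Step 1: normal form.}
Start with adapted coordinates, and apply Darboux's theorem with the parameter $\theta$ to the disks $\{\theta=\mathrm{const}\}$. Since $d\lambda$ is closed and $\gamma$ is tangent to its kernel, we obtain
\[
d\lambda=dx\wedge dy-dJ\wedge d\theta
\]
for a function $J(\theta,z)=O(|z|^2)$. The Reeb trajectories near $\gamma$ are those of the time-periodic Hamiltonian $J$.

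As $\gamma$ is irrationally elliptic, there are no resonances. By the Birkhoff normal form and Borel's lemma, after a $\theta$-dependent symplectic change of the variable $z$ fixing $0$, we have
\[
J=H(I)+J_\infty(\theta,z),\qquad I=\pi|z|^2,
\]
where $H$ is smooth, $H(0)=0$, and $J_\infty$ vanishes to infinite order along $z=0$. After multiplying $z$ by a power of $e^{2\pi i\theta}$, the new coordinates are again adapted. From now on we use them to define $\eta_0$.

Because $J_\infty$ is flat, $J$ is a smooth function of $(\theta,I,\varphi)$ up to $I=0$. Let $\hY'$ be the space $\hY$ with the smooth structure in which $(\theta,I,\varphi)$ are boundary coordinates. The form $d\lambda=dI\wedge d\varphi-dJ\wedge d\theta$ is smooth on $\hY'$. Near the boundary, its kernel is spanned by
\begin{equation}\label{eq:kernel}
\partial_\theta+(\partial_IJ)\,\partial_\varphi-(\partial_\varphi J)\,\partial_I .
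\end{equation}
On the boundary this field equals $\partial_\theta+H'(0)\,\partial_\varphi$. Hence $H'(0)=\rho>0$, and $\eta_0(R)=\rho/a$ on $\partial\hY$. On a surface $\{\varphi=\mathrm{const}\}$, the form $d\lambda$ restricts to $(\partial_IJ)\,d\theta\wedge dI$, which is nondegenerate up to $I=0$.

\smallskip
\emph{Step 2: a section with standard boundary.}
By Lemma~\ref{lem:positive}, we can choose $T$ with $L_T>0$ on $\hY$. Let $\eta=\eta_0+du$ be as in \eqref{eq:average}. Since $L_t=\rho t/a$ on $\partial\hY$, the function $u$ has a constant value $u_0$ there. Put $\kappa=\chi(r/\delta)$, extended by $1$ outside the tube, and
\[
\tilde\eta=\eta_0+d\big(\kappa\,(u-u_0)\big).
\]
Then
\[
\tilde\eta(R)=(1-\kappa)\,\eta_0(R)+\kappa\,\eta(R)+(u-u_0)\,\delta^{-1}\chi'(r/\delta)\,dr(R).
\]
Both $u-u_0$ and $dr(R)$ are $O(r)$, so the last term is $O(\delta)$. For small $\delta$, the sum of the first two terms has a positive lower bound independent of $\delta$. We fix $\delta$ so that $\tilde\eta(R)>0$ on $\hY$.

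Near the boundary we have $\tilde\eta=d\varphi$, so $\tilde\eta$ is also smooth on $\hY'$. As in Step~1 of Lemma~\ref{lem:key}, it defines a fibration $\hY'\to\T$ whose fibers are closed disks. Let $D$ be a fiber, with return map $\psi$ and return time $\tau$. The function $\tau$ is continuous and positive on $D$. By Step~1, $\psi$ is a smooth diffeomorphism of $D$ preserving the area form $d\lambda|_D$. By \eqref{eq:kernel}, it acts on $\partial D$ as the irrational rotation $\theta\mapsto\theta+1/\rho$.

The orbits $\gamma$ and $\gamma'$ form a Hopf link, and $\tilde\eta(R)>0$. Hence $\gamma'$ meets $D$ exactly once. This point is the only periodic point of $\psi$, and $\tau=b$ there.

By Moser's theorem for manifolds with boundary \cite{Ban74}, we can identify $D$ with the unit disk so that $d\lambda|_D$ is a constant multiple of the standard area form and $\theta$ is the angle on the boundary. Composing with a compactly supported area-preserving map, we move the fixed point to the origin. Thus $\psi$ satisfies the hypotheses of Theorem~\ref{thm:BLP}.

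\smallskip
\emph{Step 3: mean return times.}
On $\Int D$ we have the usual identity $\psi^*\lambda-\lambda=d\tau$. Near $\gamma$, the form $(a-J)\,d\theta+I\,d\varphi$ is smooth on $S^3$, has the same differential as $\lambda$, and has the same integral over $\gamma$. Hence there is a smooth function $v$ on $S^3$ such that
\[
\lambda-dv=(a-J)\,d\theta+I\,d\varphi\quad\text{near }\gamma .
\]
The restriction $\nu$ of $\lambda-dv$ to $D$ equals $(a-J)\,d\theta$ near $\partial D$. So it is a primitive of the area form that is smooth on the closed disk. The continuous function
\[
\sigma=\tau-(v\circ\psi-v)
\]
satisfies $d\sigma=\psi^*\nu-\nu$ on $\Int D$, and hence on $D$.

By Theorem~\ref{thm:BLP}, the Birkhoff averages of $\sigma$ converge everywhere to a constant. Since $v$ is bounded, those of $\tau$ converge to the same constant. Evaluating at the fixed point shows that this constant is $b$. Therefore $\int\tau\,d\mu_D=b$ for every $\psi$-invariant probability measure $\mu_D$.

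Every invariant probability measure $\mu$ on $\hY$ is the normalized suspension of such a measure $\mu_D$. The integral of $\tilde\eta$ along an orbit between consecutive returns is $1$. Kac's formula then gives
\[
\int\eta_0(R)\,d\mu=\int\tilde\eta(R)\,d\mu=\frac1{\int\tau\,d\mu_D}=\frac1b .
\]
The lemma now follows from \eqref{eq:measures}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pseudo} for $Y=S^3$]
The orbit $\gamma$ bounds a disk, so it is unknotted. By Lemma~\ref{lem:linking}, $\Delta_T(\gamma,b)\to0$ as $T\to\infty$. Corollary~\ref{cor:deviation} gives $\dBM(\lambda,\lambda_{a,b})=0$.
\end{proof}

\subsection{Lens spaces}\label{sec:lens}

We finish by checking that the construction can be made equivariant.

\begin{proof}[Proof of Theorem~\ref{thm:pseudo} in general]
By Theorem~\ref{thm:structure}, each of the two orbits generates $\pi_1(Y)=\Z/p\Z$. So their preimages in $S^3$ are connected, and the lift $\tilde\lambda$ of $\lambda$ is a Reeb pseudo-rotation with periods $pa$ and $pb$. Exchanging the two coordinates of $\mathbb{C}^2$ only changes $q$ in \eqref{eq:action}. We may thus assume that the orbit $\gamma$ of Section~\ref{sec:sphere} has period $pa$. By Lemma~\ref{lem:linking}, $\Delta_T(\gamma,pb)\to0$. It suffices to show that the map $\Phi$ in Lemma~\ref{lem:key} can be chosen equivariant, with a value of $q$ independent of $T$ and $\varepsilon$.

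Lift tubular coordinates from $Y$, and then multiply $z$ by a power of $e^{2\pi i\theta}$ to obtain the Seifert framing. This gives adapted coordinates in which a generator $A$ of the deck group acts by
\[
A(\theta,z)=(\theta+1/p,\,e^{2\pi iq/p}z)
\]
for some integer $q$. After averaging $\eta_0$ over the deck group, the forms $\eta_0,\eta$ and the function $u$ are $A$-invariant. Hence $\Theta\circ A=\Theta+q/p$.

If $q$ were not coprime to $p$, a nontrivial deck transformation would preserve a fiber of $\Theta$. It would then have a fixed point in $\hY$ by Brouwer's theorem, which is impossible. So $\gcd(p,q)=1$, and $\Theta$ descends to a fibration of $\hY/\langle A\rangle$ over $\R/p^{-1}\Z$ with the same disk fibers.

Choose the vector field $V$ of Lemma~\ref{lem:key} on this quotient. Identify one fiber with the model disk by a map extending the collar coordinates. Near the boundary, the first return map of $V$ agrees with the rotation that is the return map of $\partial_{\theta_2}$ in the quotient of $\partial E(pa,pb)$ by \eqref{eq:action}. By Smale's theorem, we can modify $V$ away from the boundary so that the two return maps agree on the whole disk. The resulting map $\Psi_0$ conjugates $A$ to \eqref{eq:action}. So does $\Psi$, because $r$ and $u$ are invariant.

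All the forms $\Lambda_{s,t}$ are now $A$-invariant, so the Gray isotopies commute with $A$. Therefore $\Phi$ descends to $Y$, with the same bounds on its conformal factor. Letting $T\to\infty$ and $\varepsilon\to0$, we conclude that $\dBM(\lambda,\lambda^{p,q}_{pa,pb})=0$.
\end{proof}

\begin{thebibliography}{AFLXZ20}

\bibitem[ABE25]{ABE25} A. Abbondandolo, G. Benedetti and O. Edtmair, \emph{Symplectic capacities of domains close to the ball and Banach--Mazur geodesics in the space of contact forms}, Duke Math. J. \textbf{174} (2025).

\bibitem[AGZ22]{AGZ22} P. Albers, H. Geiges and K. Zehmisch, \emph{Pseudorotations of the 2-disc and Reeb flows on the 3-sphere}, Ergodic Theory Dynam. Systems \textbf{42} (2022), 402--436.

\bibitem[AFLXZ20]{AFLXZ20} A. Avila, B. Fayad, P. Le Calvez, D. Xu and Z. Zhang, \emph{On mixing diffeomorphisms of the disc}, Invent. Math. \textbf{220} (2020), 673--714.

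\bibitem[Ban74]{Ban74} A. Banyaga, \emph{Formes-volume sur les vari\'et\'es \`a bord}, Enseign. Math. (2) \textbf{20} (1974), 127--131.

\bibitem[BHS21]{BHS21} D. Bechara Senior, U. Hryniewicz and P. Salom\~ao, \emph{On the relation between action and linking}, J. Mod. Dyn. \textbf{17} (2021), 319--336.

\bibitem[BLP23]{BLP} D. Bechara Senior, P. Le Calvez and A. Pirnapasov, \emph{The asymptotic mean action and the asymptotic linking number for pseudo-rotations}, arXiv:2312.17087.

\bibitem[Bra15]{Bra15} B. Bramham, \emph{Periodic approximations of irrational pseudo-rotations using pseudoholomorphic curves}, Ann. of Math. (2) \textbf{181} (2015), 1033--1086.

\bibitem[CWZ26]{CWZ26} Y. Chang, J. Wang and J. Zhou, \emph{Quantitative rigidity of pseudo-rotations on the two-torus and Sarnak's conjecture}, arXiv:2608.26976.

\bibitem[CG19]{CG19} D. Cristofaro-Gardiner, \emph{Symplectic embeddings from concave toric domains into convex ones}, J. Differential Geom. \textbf{112} (2019), 199--232.

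\bibitem[CHHL23a]{CHHLa} D. Cristofaro-Gardiner, U. Hryniewicz, M. Hutchings and H. Liu, \emph{Contact three-manifolds with exactly two simple Reeb orbits}, Geom. Topol. \textbf{27} (2023), 3801--3831.

\bibitem[CHHL23b]{CHHLb} D. Cristofaro-Gardiner, U. Hryniewicz, M. Hutchings and H. Liu, \emph{Proof of Hofer--Wysocki--Zehnder's two or infinity conjecture}, arXiv:2310.07636.

\bibitem[Edt24]{Edt24} O. Edtmair, \emph{Disk-like surfaces of section and symplectic capacities}, Geom. Funct. Anal. \textbf{34} (2024), 1399--1459.

\bibitem[Eli92]{Eli92} Y. Eliashberg, \emph{Contact 3-manifolds twenty years since J. Martinet's work}, Ann. Inst. Fourier \textbf{42} (1992), 165--192.

\bibitem[EH96]{EH96} Y. Eliashberg and H. Hofer, \emph{Unseen symplectic boundary}, in Manifolds and geometry (Pisa, 1993), Cambridge Univ. Press, 1996, 178--189.

\bibitem[EM21]{EM21} Y. Eliashberg and N. Mishachev, \emph{The space of tight contact structures on $\R^3$ is contractible}, arXiv:2108.09452.

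\bibitem[Gei08]{Gei08} H. Geiges, \emph{An introduction to contact topology}, Cambridge Univ. Press, 2008.

\bibitem[Gir02]{Gir02} E. Giroux, \emph{G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures}, Proceedings of the ICM (Beijing, 2002), Vol. II, 405--414.

\bibitem[HWZ98]{HWZ98} H. Hofer, K. Wysocki and E. Zehnder, \emph{The dynamics on three-dimensional strictly convex energy surfaces}, Ann. of Math. (2) \textbf{148} (1998), 197--289.

\bibitem[Hry20]{Hry20} U. Hryniewicz, \emph{A note on Schwartzman--Fried--Sullivan theory, with an application}, J. Fixed Point Theory Appl. \textbf{22} (2020).

\bibitem[Kat73]{Kat73} A. Katok, \emph{Ergodic perturbations of degenerate integrable Hamiltonian systems}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{37} (1973), 539--576.

\bibitem[McD09]{McD09} D. McDuff, \emph{Symplectic embeddings of 4-dimensional ellipsoids}, J. Topol. \textbf{2} (2009), 1--22.

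\bibitem[Ops07]{Ops07} E. Opshtein, \emph{Maximal symplectic packings in $\mathbb{P}^2$}, Compos. Math. \textbf{143} (2007), 1558--1575.

\bibitem[Rab78]{Rab78} P. Rabinowitz, \emph{Periodic solutions of Hamiltonian systems}, Comm. Pure Appl. Math. \textbf{31} (1978), 157--184.

\bibitem[RZ21]{RZ21} D. Rosen and J. Zhang, \emph{Relative growth rate and contact Banach--Mazur distance}, Geom. Dedicata \textbf{215} (2021), 1--30.

\bibitem[Sch57]{Sch57} S. Schwartzman, \emph{Asymptotic cycles}, Ann. of Math. (2) \textbf{66} (1957), 270--284.

\bibitem[Sma59]{Sma59} S. Smale, \emph{Diffeomorphisms of the 2-sphere}, Proc. Amer. Math. Soc. \textbf{10} (1959), 621--626.

\end{thebibliography}

\end{document}
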